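\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheorem{lemma}{Lemma}[subsection]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theoremintro}{Theorem}
\newtheorem{corollaryintro}[theoremintro]{Corollary}
\newtheorem*{theorem*}{Theorem}
\numberwithin{equation}{section}

\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Err}{Err}
\DeclareMathOperator{\re}{Re}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\LL}{\mathbf{L}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
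\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\fM}{\mathfrak{M}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fN}{\mathfrak{N}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fS}{\mathfrak{S}}
\newcommand{\sm}{\smallsetminus}

\title{Equidistribution of curves in complete intersections\\ of index at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $V\subset\PP^n$ be a smooth complex Fano hypersurface of degree $d\geq2$ and dimension at least $3$, and let $\sC$ be a smooth projective curve. We show that $(\sC,V)$ satisfies Faisant's equidistribution principle in the weight topology if and only if $n\geq d+2$. Burel had proved the principle for $n$ exponentially large in $d$. More generally, we prove it for every smooth complete intersection of index at least $3$ over the function field of $\sC$. Jet conditions are allowed at all places, and their length may grow linearly with the degree of the curves.
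\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background}

Birch's theorem \cite{Bir62} counts the zeros of a non-singular form of degree $d$ in more than $2^d(d-1)$ variables. Over function fields such counts have geometric consequences. Browning and Vishe \cite{BV17} used them to show that spaces of rational curves on hypersurfaces of low degree are irreducible of the expected dimension, and Hase-Liu \cite{HL24} treated curves of higher genus. Browning and Sawin \cite{BS20} carried out the circle method on cohomology groups.

Faisant \cite{Fai25}, following a question of Peyre, made a finer prediction. Consider the space of curves of large degree on a Fano variety which have prescribed jets at finitely many points and meet a suitable dense open set $U$. His \emph{equidistribution principle} says that the normalised class of this space converges, in a completed Grothendieck ring, to a motivic Euler product. Bilu and Browning \cite{BB25} proved this for rational curves without jet conditions on hypersurfaces in Birch's range. Burel obtained the full principle.

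\begin{theorem*}[\cite{Bur26}, theorem 3, simplified]
Let $V\subset\PP^n_\C$ be a smooth hypersurface of degree $d$, where $d\geq3$ and $n\geq2^d(d-1)$, or $d=2$ and $n\geq8$. For every smooth projective curve $\sC$, the pair $(\sC,V)$ satisfies the equidistribution principle in the weight topology, with $U=V$.
\end{theorem*}

The exponential bound comes from Weyl differencing. For counting points over $\mathbb{F}_q(t)$, with $q$ large and of characteristic greater than $d$, Hase-Liu \cite{HL26} lowered it to $n\geq2d(d-1)$. For \emph{general} hypersurfaces, geometric methods give information on dimensions as soon as $n\geq d+2$; see Riedl and Yang \cite{RY19} for genus zero, and Jovinelly, Lehmann and Riedl \cite{JLR26} for any genus.

We prove equidistribution for \emph{all} smooth hypersurfaces with $n\geq d+2$, and show that this range is optimal.

\subsection{Our framework}

Let $\sC$ be a smooth connected projective complex curve of genus $g$, with Jacobian $J(\sC)$. Let $M$ be a line bundle on $\sC$, and let $f=(f_1,\dots,f_c)$ be forms in $x_0,\dots,x_n$ of degrees $d_j\geq2$, with coefficients in $H^0(\sC,M)$. They define $\sV\subset\sC\times\PP^n$. We assume that the generic fibre of $\sV\to\sC$ is smooth of dimension $m:=n-c$, and put
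\[
d:=\max_j d_j,\qquad r:=n+1-\sum_j d_j .
\]
Thus $r$ is the index, and $m\geq r$. Write $V_p$ for the fibre at $p$, $\tilde V_p$ for its affine cone, and $\tilde V_p^*:=\tilde V_p\sm\{0\}$.

By the Nullstellensatz, there are an integer $N\geq2$ and an effective divisor $\Delta$ such that, locally on $\sC$,
\begin{equation}\label{null}
\cO(-\Delta)\cdot(x_0,\dots,x_n)^{N-1}\,\cO[x]^c\ \subset\ df\big(\cO[x]^{n+1}\big)+(f_1,\dots,f_c)\,\cO[x]^c .
\end{equation}
The fibres outside $\Delta$ are smooth. In the \emph{constant case} $\sV=\sC\times V$, which for $c=1$ is the setting of \cite{Bur26}, we take $M=\cO$ and $\Delta=0$.

Let $S\geq2\Delta$ be an effective divisor of degree $l$, with support $|S|$. Let $W$ be a constructible set of sections $S\to\sV$ which lift to formal sections. Any jet conditions can be put in this form by enlarging $S$. For $\phi\in W$, let $\delta(\phi)$ be the length of the cokernel of $df$ along a formal lift. By (\ref{null}) it is bounded and independent of the lift. Set
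\[
\vol(W):=\sum_\delta\big[\{\phi\in W:\delta(\phi)=\delta\}\big]\,\LL^{\delta-ml},\qquad \LL:=[\mathbb{A}^1].
\]
In the constant case, $\vol(W)=[W]\LL^{-ml}$. For $U\subset\sV$ open, let $\Hom^e(\sC,\sV|W)_U$ be the space of sections of degree $e$ with respect to $\cO_{\PP^n}(1)$ which meet $U$ and whose restriction to $S$ lies in $W$.

As in \cite{BB25,Bur26}, we first study \emph{naive spaces}, in which base points are allowed. A \emph{datum} on $S$ is a pair $(L,w)$, where $L$ is a line bundle of degree $e$ and $w\in H^0(S,L)^{n+1}$ is nowhere zero and lifts to a formal solution of $f=0$. Put
\[
\cM(L,w):=\{u\in H^0(\sC,L)^{n+1}: f(u)=0,\ u|_S=w\}.
\]
Its expected dimension is
\[
\xi:=re+(m+1)(1-g-l)-c\deg M+\delta(w).
\]
A \emph{family of data} is an algebraic family of pairs $(L,w)$, parametrised by a variety $\cE$, with $e$, $S$ and $\delta$ fixed. We write $\cM(\cE)$ for the total space of the $\cM(L,w)$. A subscript $U$ means that $u\neq0$ and that the section defined by $u$ meets $U$.

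All constants, including those implied by $O(\cdot)$, may depend on $\sC$ and $f$, but not on $e$, $S$, $W$ or $\cE$.

\subsection{Results}

We write $\wt$ for the weight function on the Grothendieck ring (see subsection \ref{ss_GR}).

\begin{theoremintro}\label{th_naive}
Assume $r\geq3$. There are a dense open subset $U$ of $\sV|_{\sC\sm|\Delta|}$ and constants $\varepsilon,C>0$ such that, for every family of data $\cE$,
\[
\wt\big(\LL^{-\xi}[\cM(\cE)_U]-[\cE]\,\fS_S\big)\leq2\dim\cE-\varepsilon e+C(l+1),
\]
where
\[
\fS_S:=\prod_{p\in\sC\sm|S|}\left(\frac{1-\LL^{-1}}{1-\LL^{-r}}\cdot\frac{[V_p]}{\LL^m}\right).
\]
In the constant case, $U$ comes from an open subset of $V$ which does not depend on $\sC$.
\end{theoremintro}

\begin{theoremintro}[Equidistribution in index at least three]\label{th_main}
Assume $r\geq3$ and let $U$ be as above. There are $\varepsilon,C>0$ such that, for all $e$, $S$ and $W$,
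\begin{multline*}
\LL^{-(re+m(1-g)-c\deg M)}\,[\Hom^e(\sC,\sV|W)_U]\\
=\frac{[J(\sC)]}{\LL^g}\,(1-\LL^{-1})^{\#|S|-1}\,\vol(W)\prod_{p\in\sC\sm|S|}\left((1-\LL^{-1})\frac{[V_p]}{\LL^m}\right)+\mathscr{E}_e ,
\end{multline*}
with $\wt(\mathscr{E}_e)\leq-\varepsilon e+C(l+1)$. In particular, the equidistribution principle holds in the weight topology.
\end{theoremintro}

\begin{corollaryintro}\label{cor_irr}
Assume $r\geq3$. There is a constant $C'$ with the following property. If $W$ is irreducible and locally closed, $\delta$ is constant on $W$, and $e\geq C'(l+1)$, then $\Hom^e(\sC,\sV|W)_U$ is irreducible of dimension
\[
re+m(1-g-l)-c\deg M+\delta+\dim W .
\]
\end{corollaryintro}

The next statement shows that the hypothesis on $r$ is necessary, and discusses the role of $U$.

\begin{theoremintro}\label{th_sharp}
Let $V\subset\PP^n_\C$ be a smooth Fano complete intersection of dimension at least $3$, and let $\sC$ be a smooth projective curve.
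\begin{enumerate}
\item The equidistribution principle holds for $(\sC,V)$ in the weight topology if and only if $r\geq3$. For a hypersurface, this means $n\geq d+2$.
\item Let $V$ be a hypersurface with $n\geq d+2$. If $V$ is general, or if $n\geq2d(d-1)$, one can take $U=V$ in the three statements above.
\item For the Fermat hypersurface with $n\leq2d-1$, one cannot take $U=V$.
\end{enumerate}
\end{theoremintro}

For cubics, the range $n\geq16$ of \cite{Bur26} thus becomes $n\geq5$; for quartics, $n\geq48$ becomes $n\geq6$.

Within its range, Burel's theorem is more precise in two respects. Its constants are explicit and uniform in $V$ and $\sC$, and its identity holds relative to $J(\sC)\times W$. We do not address whether equidistribution can be restored for $r\leq2$ by removing a dense thin set.

\subsection{Structure of the paper}

Section \ref{s_prelim} collects facts on weights, exponential sums, constructible complexes and jet schemes.

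Section \ref{s_CM} proves theorem \ref{th_naive}. Our major arcs are those of \cite{HL24,Bur26}, but we do not bound individual sums on the minor arcs. We place the naive space in a cone, and use the contraction of this cone to write the whole minor arc contribution as the cohomology of a complex supported on the solutions. Solutions with few base points do not contribute, provided that some of the prescribed values are generic. Solutions with more than $k$ base points have codimension about $(r-1)k$, and estimating the complex there loses about $k$ degrees. This is where $r\geq3$ is used. The same complexes bound families of curves in proper subvarieties, which lets us remove the genericity assumption.

Section \ref{s_Hom} deduces the other results.

\section{Preliminaries}\label{s_prelim}

We assume $r\geq3$ until subsection \ref{ss_fail}. Cohomology has coefficients in $\Q$, and functors on sheaves are derived.

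\subsection{Grothendieck rings}\label{ss_GR}

We recall some material from \cite{Bil23}; see also \cite{BB25,Fai25}. For a complex variety $T$, let $\mathscr{M}_T:=K_0(\mathrm{Var}_T)[\LL^{-1}]$. The weight $\wt$ of a class in $\mathscr{M}_\C$ is the largest weight occurring in its Hodge realisation. We work in the completion for $\wt$. The relative weight $\wt_T$ is defined likewise, using variations of Hodge structure on the strata of $T$, and is normalised by $\wt_T(1)=0$.

A variety $X$ has weight $2\dim X$. Up to a class of negative weight, $\LL^{-\dim X}[X]$ is the number of components of maximal dimension.

Let $X$ be a smooth curve and $c_i\in\mathscr{M}_X$. The motivic Euler product is the series
\[
\prod_{p\in X}\Big(1+\sum_{i\geq1}c_{i,p}T^i\Big):=\sum_\mu\Conf^\mu\big((c_i)_i\big)\,T^{\sum i\mu_i}.
\]
Here $\mu$ runs over partitions, and $\Conf^\mu$ is the class of configurations of distinct points of $X$, of which $\mu_i$ carry a label in $c_i$. The product is multiplicative in the factors and under decompositions of $X$. Kapranov's zeta function is $Z_X(T):=\sum_k[\Sym^kX]T^k=\prod_p(1-T)^{-1}$.

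One has $\wt\Conf^\mu\leq\sum_i\mu_i(\wt_X(c_i)+2)$. So if $\wt_X(c_i)\leq-2-\eta i$ with $\eta>0$, the coefficient of $T^j$ has weight at most $-\eta j$, and the series converges at $T=1$. Grouping partitions by length shows that its value there is that of $\prod_p(1+(\sum_ic_{i,p})T)$. This value is written $\prod_p(1+\sum_ic_{i,p})$.

\subsection{Exponential sums}

Let $X$ be a variety with a $\Gm$-action and a function $\varphi$ of weight one, called the \emph{phase}. Put
\[
X^+:=\{\re\varphi\geq0\},\qquad H^i_+(X):=H^i_c(X^+),\qquad\langle X\rangle:=[\varphi^{-1}(0)]-[\varphi^{-1}(1)].
\]
The groups $H^i_+$ satisfy excision. They also satisfy the K\"unneth formula for sums of phases, because $\varphi_!\Q$ is conic (\cite{KS90}, section 3.7).

A closed half-space has no compactly supported cohomology. Hence a family of affine spaces on which the phase is affine and non-constant contributes nothing to $H_+^*$, and it also contributes nothing to $\langle\cdot\rangle$. We call this \emph{orthogonality}.

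\begin{lemma}\label{lem_weight}
Let $\pi:X\to T$ be $\Gm$-invariant. Then $\pi_!\Q_{X^+}$ is algebraically constructible. If $H^i_+(X_y)=0$ for all $y\in T$ and $i>\beta$, then $\wt_T\langle X\rangle\leq\beta$ and $\wt\langle X\rangle\leq\beta+2\dim T$.
\end{lemma}

\begin{proof}
Let $X_0,X_1$ be the fibres of $\varphi$ over $0,1$. Then $X\sm X_0\simeq X_1\times\Gm$, and the punctured closed half-plane has the cohomology $H^1_c(\Gm)=\Q(0)$ in degree one only. We obtain a triangle
\[
\pi_!\Q_{X^+}\longrightarrow\pi_!\Q_{X_0}\longrightarrow\pi_!\Q_{X_1},
\]
which proves constructibility. The second arrow is a K\"unneth component of the boundary map of $(X,X_0)$, so it respects mixed Hodge structures. Under the hypothesis, it is an isomorphism in degrees $>\beta$ on each fibre. By the Leray spectral sequence, it is an isomorphism in degrees $>\beta+2\dim T$ on total spaces. We conclude because $H^i_c$ has weights at most $i$.
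\end{proof}

\subsection{Constructible complexes}

We use two standard facts.

\emph{Contraction} (\cite{Spr84}; \cite{KS90}, section 3.7). Let $\pi$ be a vector bundle with zero section $\iota$, on whose fibres $\Gm$ acts with positive weights. Then $\iota^!\cF=\pi_!\cF$ for every equivariant complex $\cF$. In particular, let $A$ be a vector space with positive weights and $\iota:Q\hookrightarrow A$ a closed cone. Then
\begin{equation}\label{contr}
R\Gamma_c(Q,\iota^!\cF)=R\Gamma_c(A,\cF),
\end{equation}
since both sides are the costalk at the vertex.

\emph{Perverse degrees.} Write $\cF\in{}^pD^{\leq\beta}$ if $\dim\operatorname{supp}\mathcal{H}^j\cF\leq\beta-j$ for all $j$. This property is preserved by quasi-finite pull-back. On a variety $\Sigma$, it implies $H^i_c(\Sigma,\cF)=0$ for $i>\beta+\dim\Sigma$. If the closed embedding $\iota$ is locally defined by $k$ equations, then $\iota^!$ sends ${}^pD^{\leq\beta}$ to ${}^pD^{\leq\beta+k}$, by Artin vanishing (\cite{BBD82}, section 4.1).

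We also need a criterion for a $!$-restriction to vanish. Put $\mathfrak{o}:=\C[[s]]$, and write $v\equiv0$ if all coordinates of $v$ lie in $s\mathfrak{o}$.

\begin{lemma}\label{lem_SS}
Let $H$ be a smooth variety, $B$ and $B'$ vector spaces, and $G:H\times B'\to B$ a morphism with zero set $Y$. Assume that, for all $y\in H(\mathfrak{o})$, $z\in sB'(\mathfrak{o})$ and $\alpha\in B^\vee\otimes\C((s))$,
\[
\alpha\otimes G(y,z)\equiv0\ \text{ and }\ \alpha\circ d_yG\equiv0\quad\Longrightarrow\quad\alpha\circ d_zG\equiv0 .
\]
Let $\cF$ be a constructible complex on $B'$ whose costalk at $0$ vanishes. Then the $!$-restriction of $\Q_Y\otimes\mathrm{pr}_2^*\cF$ to $H\times\{0\}$ is zero.
\end{lemma}

\begin{proof}
By \cite{KS90}, proposition 6.2.4 and corollary 6.4.4, every covector in the singular support of $\Q_Y=G^*\Q_{\{0\}}$ is a limit of covectors $\alpha_k\circ dG(y_k,z_k)$ with $\alpha_k\otimes G(y_k,z_k)\to0$. By curve selection and the hypothesis, the singular support contains no non-zero covector $(0,\zeta)$ over $H\times\{0\}$. Since it is closed and conic, the same holds over a neighbourhood.

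On that neighbourhood, proposition 5.4.14 of \cite{KS90} gives
\[
\Q_Y\otimes\mathrm{pr}_2^*\cF=\mathcal{H}om(\mathcal{D},\mathrm{pr}_2^*\cF),\qquad\mathcal{D}:=\mathcal{H}om(\Q_Y,\Q).
\]
If $\iota$ is the inclusion of $H\times\{0\}$, the $!$-restriction is $\mathcal{H}om(\iota^*\mathcal{D},\iota^!\mathrm{pr}_2^*\cF)$. It vanishes by smooth base change.
\end{proof}

\subsection{Jet schemes}

Let $p\notin|\Delta|$, let $\tau$ be a uniformiser at $p$, and put $\cO_i:=\C[\tau]/\tau^i$. Let $J_i\subset\cO_i^{n+1}$ be the set of solutions of $f=0$, and $J_i^{\geq k}$ the subset of multiples of $\tau^k$. As $p$ varies, we obtain classes over $\sC\sm|\Delta|$,
\[
\sigma_i:=\LL^{-(m+1)i}[J_i]-\LL^{-(m+1)(i-1)}[J_{i-1}]\qquad(i\geq1).
\]
Let $X_i$ be the set of pairs $(u,\alpha)\in\cO_i^{n+1}\times(\cO_i^c)^\vee$ such that $\alpha$ does not vanish on $\tau^{i-1}\cO_i^c$, with phase $\alpha(f(u))$. Orthogonality gives $\langle X_i\rangle=\LL^{(n+1)i}\sigma_i$, and an exact sequence
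\begin{equation}\label{locseq}
H^j_+(X_i)\to H_c^{j-2ci}(J_i)\to H_c^{j-2c(i-1)}(J_{i-1}\times\mathbb{A}^{n+1})\to H_+^{j+1}(X_i).
\end{equation}

\begin{lemma}\label{lem_local}
\begin{enumerate}
\item For $0\leq k\leq i$, $\dim J_i^{\geq k}\leq(m+1)i-rk$.
\item $H^j_+(X_i)=0$ for $j>2(n+1)i-2-i/d$. Hence $\sigma_i$ has relative weight at most $-2-i/d$.
\item $1+\sum_{i\geq1}\sigma_{i,p}=\LL^{-m-1}[\tilde V_p^*]\,(1-\LL^{-r})^{-1}$, as classes over $\sC\sm|\Delta|$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) We use induction on $i$. For $k\geq1$, write $u=\tau^kv$. Then $J_i^{\geq k}$ is the cone of all $v\in\cO_{i-k}^{n+1}$ such that $\tau^{\max(i-d_jk,0)}$ divides $f_j(v)$ for each $j$. Inside it, $J_{i-k}$ is cut out by at most $k\sum_j(d_j-1)=k(m+1-r)$ homogeneous equations. This gives the bound for $k\geq1$. The case $k=0$ follows, since $J_i\sm J_i^{\geq1}$ is smooth of dimension $(m+1)i$.

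(2) For $i=1$, the middle arrow of (\ref{locseq}) is the Gysin map, which is an isomorphism in top degree. By the Lefschetz theorem, $H_c^j(\tilde V_p)=0$ for $m+2<j<2m+2$. So $H_+^j(X_1)=0$ for $j>2(n+1)-m$, and $m\geq3$.

Let $i\geq2$. Consider the locus where $u=\tau^kv$ with $v(0)\neq0$, for a fixed $k$ such that $2(d-1)k<i-1$. If $v(0)\notin\tilde V_p$, then $\tau^{i-1}$ does not divide $f(u)$, and the sum over $\alpha$ vanishes. If $v(0)\in\tilde V_p^*$, put $h:=i-1-(d-1)k$. Then $h>k$ and $2h\geq i$, so
\[
f(u+\tau^hy)=f(u)+\tau^hdf(u)y .
\]
The image of the linear term contains $\tau^{i-1}\cO_i^c$, so the sum over $y$ vanishes.

We may therefore restrict (\ref{locseq}) to multiples of $\tau^k$, where $k:=\lceil(i-1)/(2d-2)\rceil$. By (1), $H_+^j(X_i)=0$ for $j>2(n+1)i-2rk+1$. Finally $k\geq\max(1,i/2d)$, so $2rk-1\geq2+3k\geq2+i/d$. The weight bound follows from lemma \ref{lem_weight}.

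(3) For $i>dk$, Hensel's lemma shows that $J_i^{\geq k}\sm J_i^{\geq k+1}$ has class $[\tilde V_p^*]\LL^{(m+1)(i-1)-rk}$. Sum over $k$, bound the remainder by (1), and let $i\to\infty$.
\end{proof}

In particular, $\fS_S$ is the value at $T=1$ of $\prod_{p\notin|S|}(1+\sum_i\sigma_{i,p}T^i)$. The coefficient of $T^j$ in this series has weight at most $-j/d$.

\section{Circle method}\label{s_CM}

\subsection{Framework}

Fix a non-constant map $t:\sC\to\PP^1$, of degree $\gamma$. Later we shall compose it with automorphisms of $\PP^1$; this does not affect any constant. Until the end of subsection \ref{ss_min}, we suppose that $e$ is large and $l\leq e/8$, and we put
\[
R:=\lfloor e/(20N\gamma)\rfloor .
\]

Let $(L,w)$ be a datum and $\hat w$ a formal lift of $w$. Define a subsheaf $E\subset\bigoplus_jL^{d_j}\otimes M(-S)$ as follows. It is the whole sheaf outside $S$, and its completion at $p\in|S|$ is the image of $L(-S)^{n+1}$ under $df(\hat w)$.

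The multiplicity $l_p$ of $p$ in $S$ exceeds its multiplicity in $\Delta$. By (\ref{null}), $E$ therefore depends only on $w$, and all multiples of $\tau^{2l_p}$ lie in $\tau E$ near $p$. Taylor's formula gives:
\begin{equation}\label{atS}
\parbox{0.85\textwidth}{at $p\in|S|$, the polynomial map $v\mapsto f(\hat w+\tau^{l_p}v)$ has coefficients in $E$, and its reduction modulo $\tau E$ is linear and surjective.}
\end{equation}

Put
\[
A_1:=\{u\in H^0(L)^{n+1}:u|_S=w\},\qquad B:=H^0(E),\qquad a:=\dim A_1,\qquad b:=\dim B .
\]
Then $f$ maps $A_1$ to $B$, and $a-b=\xi$. We give $A_1\times B^\vee$ the phase $\alpha(f(u))$. By orthogonality,
\begin{equation}\label{init}
\langle A_1\times B^\vee\rangle=\LL^b[\cM(L,w)] .
\end{equation}

For an effective divisor $Z$, let $\Lambda_Z\subset B^\vee$ be the annihilator of $H^0(E(-Z))$. The major and minor arcs of level $j$ are
\[
\fM_j:=\bigcup_{\deg Z=j}\Lambda_Z,\qquad\fm_j:=B^\vee\sm\fM_j .
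\]
If $\deg Z\leq6N\gamma R$, then $H^1(L(-2S-Z))=H^1(E(-Z))=0$. Hence $\Lambda_Z\cap\Lambda_{Z'}=\Lambda_{\min(Z,Z')}$ for divisors of degree at most $3N\gamma R$. For $j\leq3N\gamma R$, the set $\fM_j$ is closed, and each $\alpha\in\fM_j$ lies in $\Lambda_Z$ for a unique minimal divisor $Z(\alpha)$.

\subsection{Major arcs}

\begin{proposition}\label{prop_maj}
\begin{enumerate}
\item For $1\leq j\leq3N\gamma R$, we have $H^i_+(A_1\times(\fM_j\sm\fM_{j-1}))=0$ for $i>2a-j/d$.
\item Over a family of data $\cE$, the total class $\LL^{-a}\langle A_1\times\fM_R\rangle$ differs from $[\cE]\fS_S$ by a class of weight at most $2\dim\cE-R/d$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) Fix $Z=Z(\alpha)$, of degree $j$. The space $A_1$ maps onto the affine space of extensions of $w$ to $S+Z$. By the K\"unneth formula, the contribution of $Z$ is a shifted tensor product of local sums.

At a point of $S$, the local sum vanishes: by (\ref{atS}), the phase is a non-constant affine function of the last coefficient of $v$. At any other point, it is the cohomology of some $X_i$. By lemma \ref{lem_local}, the contribution of $Z$ lies in degrees at most $2a-2\#|Z|-j/d$. The divisors with the same multiplicities as $Z$ form a variety of dimension $\#|Z|$, so the Leray spectral sequence gives the claim.

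(2) Put $X:=\sC\sm|S|$. Let $\theta_j$ be the total class $\LL^{-a}\langle A_1\times(\fM_j\sm\fM_{j-1})\rangle$ over $\cE$, with $\fM_{-1}=\varnothing$. As in (1), only those $\alpha$ with $Z(\alpha)\subset X$ contribute to it.

We sum over all pairs $(Z,\alpha)$ with $Z\in\Sym^jX$ and $\alpha\in\Lambda_Z$ in two ways. First we write $Z=Z(\alpha)+Z'$; then we apply orthogonality to $\Lambda_Z$. For $j\leq R$, this gives
\[
\sum_{i\leq j}\theta_i\,[\Sym^{j-i}X]=\LL^{-(m+1)j}[\mathcal{J}_j].
\]
Here $\mathcal{J}_j$ parametrises a datum in $\cE$, a divisor $Z\in\Sym^jX$, and a solution of $f=0$ in $H^0(Z,L)^{n+1}$.

The family of bundles $L$ is Zariski locally trivial on $X\times\cE$. By the definition of Euler products, the right-hand side is therefore the coefficient of $T^j$ in $[\cE]\prod_{p\in X}\sum_i\LL^{-(m+1)i}[J_{i,p}]T^i$. Dividing by $Z_X(T)$, we find that $\theta_j$ is the coefficient of $T^j$ in $[\cE]\prod_{p\in X}(1+\sum_i\sigma_{i,p}T^i)$. The claim follows by summing over $j\leq R$.
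\end{proof}

\subsection{Minor arcs}\label{ss_min}

In this subsection we assume that $S=S_0+P$, where $P=t^*(\infty)$ is reduced and disjoint from $S_0\geq2\Delta$. Write $w=(w_0,x)$, with $x\in\prod_{p\in P}\tilde V_p^*$. We call $x$ \emph{generic} if it is a generic point of this variety over a finitely generated field $k_0$ over which $\sC$, $f$, $t$, $L$, $w_0$ and the auxiliary choices below are defined. These choices do not depend on $x$, so generic points are dense.

\begin{proposition}\label{prop_min}
If $x$ is generic, then $H^i_+(A_1\times\fm_R)=0$ for $i>2a-R/d+O(l)$.
\end{proposition}

We take $x$ generic for the rest of the subsection.

\subsubsection{Passing to a cone}

We use a Rees construction, as in Pinkham's degeneration of a curve to a cone \cite{Pin74}. For a vector bundle $\cF$ on $\sC$, put
\[
\Gamma(\cF):=\bigoplus_{k\in\mathbb{Z}}H^0(\cF(kP)).
\]
Let $\lambda\in H^0(\cO(P))$ be the section $1$. Since $t_*\cF$ splits, $\Gamma(\cF)$ is a free graded $\C[t,\lambda]$-module.

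Choose homogeneous bases of $\Gamma(L(-S_0)^{n+1})$ and $\Gamma(E(P))$. Denote the first by $\epsilon_1,\dots,\epsilon_\nu$, with degrees $-a_i$. Let the second have degrees $-b_1,\dots,-b_\rho$. Here $\nu=(n+1)\gamma$ and $\rho=c\gamma$, and all $a_i,b_j$ are at least $6NR$. Choose $u^0\in H^0(L)^{n+1}$ which equals $\hat w$ on $2S_0$ and vanishes on $P$. By (\ref{atS}),
\[
f\Big(u^0+\sum_iX_i\epsilon_i\Big)\in\Gamma(E(P))[X_1,\dots,X_\nu].
\]
Let $\Phi_j(t,\lambda,X)$ be its coordinates. If $t$ and $\lambda$ have weight $1$ and $X_i$ has weight $a_i$, then $\Phi_j$ is homogeneous of weight $b_j$. The equations $\Phi(1,0,X)=0$ define $\prod_{p\in P}\tilde V_p$, so we view $x$ as a point of $\C^\nu$. We write $d\Phi$ for the differential with respect to $X$.

Let $A$ be the affine space of pairs $(\lambda,X)$, where $\lambda\in\C$ and
\[
X_i=x_it^{a_i}+(\text{terms of lower degree})\in\C[t].
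\]
Substitution in $\Phi$ gives a map
\[
F:A\longrightarrow\bigoplus_j\C[t]_{<b_j}=B .
\]
On the slice $\lambda=1$, it is $f:A_1\to B$. Give weight $1$ to $\lambda$, and weight $k$ to the coefficients of $t^{a_i-k}$ and $t^{b_j-k}$. All weights on $A$ and $B$ are then positive, and $F$ is equivariant. So $\iota:Q:=F^{-1}(0)\hookrightarrow A$ is a cone.

Let $T\subset B^\vee$ be locally closed, and stable under scalars and under the dual of this action. With $\pi:A\times B^\vee\to A$ the projection, put
\[
\cW(T):=\pi_!\,\Q_{\{\lambda\neq0,\ \alpha\in T,\ \re\alpha(F)\geq0\}},\qquad\cK(T):=\iota^!\cW(T).
\]
The action identifies $\{\lambda\neq0\}$ with $\Gm\times A_1$. By (\ref{contr}), we have, naturally in $T$,
\begin{equation}\label{cone}
H^*_c(Q,\cK(T))=H_c^*(\Gm)\otimes H^*_+(A_1\times T).
\end{equation}

The sets $\fM_j$ need not be stable under the action. We therefore also use divisors $Z\in\PP^j=\Sym^j\PP^1$, and put
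\[
\fN_j:=\bigcup_{Z\in\PP^j}\Lambda_{Nt^*Z},\qquad\fn_j:=B^\vee\sm\fN_j\qquad(0\leq j\leq3R).
\]
These sets are stable, and $\fM_j\subset\fN_j\subset\fM_{N\gamma j}$.

\paragraph{The based case.}
For a smooth complex complete intersection $V$ and $x\in\tilde V^*$, let
\[
Q_e(x):=\{u\in\C[\tau]_{\leq e}^{n+1}:u(0)=x,\ f(u)=0\}.
\]
We view its elements as sections of $\cO_{\PP^1}(e)^{n+1}$. If $x$ is generic, all rational curves through its image in $V$ are free (\cite{Kol96}, II.3.11). Hence the elements with exactly $k$ base points, counted with multiplicity, form a set of dimension at most
\begin{equation}\label{based}
k+r(e-k)\leq re-2k .
\end{equation}

Suppose that $\sC=\PP^1$, $t=1/\tau$, $S_0=0$ and $\sV=\PP^1\times V$. Then $\Phi=f$ does not involve $\lambda$. We may omit the coordinate $\lambda$ and the condition $\lambda\neq0$, so that $\dim A=a$ and $Q=Q_e(x)$. We call this the \emph{based case}. The next three lemmas hold in this case too, with $\lambda$ omitted from their proofs.

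\begin{lemma}\label{lem_q}
For each $k\geq0$, there exist
\begin{itemize}
\item a stable open set $A^k\subset A$ with $\dim(Q\sm A^k)\leq re-2k+O(1)$,
\item an equivariant bundle of affine spaces $\hat A\to A^k$, with $\hat A$ affine,
\item a monic polynomial $q\in\cO(\hat A)[t]$ of degree $k$, homogeneous of weight $k$,
\end{itemize}
such that
\begin{equation}\label{ideal}
q^{N-1}\,\cO(\hat A)[t]^\rho\ \subset\ d\Phi\big(\cO(\hat A)[t]^\nu\big)+(F_1,\dots,F_\rho)\,\cO(\hat A)[t]^\rho .
\end{equation}
\end{lemma}

\begin{proof}
Write $\Gamma_A(\cF):=\Gamma(\cF)\otimes_{\C[\lambda]}\cO(A)$. Let $u=u^0+\sum X_i\epsilon_i\in\Gamma_A(L)^{n+1}$ be the universal section, and put
\[
I:=\sum_iu_i\,\Gamma_A(L^{-1})\subset\Gamma_A(\cO),\qquad\mathcal{N}:=\Gamma_A(\cO)/I .
\]

We first look at $\lambda=0$. For a line bundle $\cF$, taking leading terms along $P$ embeds $\Gamma(\cF)/\lambda$ in $\bigoplus_{p\in P}\cF|_p[t^{\pm1}]$. In degree $j$, the image is zero if $\deg\cF(jP)<0$, and is everything if $\deg\cF(jP)\geq2g+\gamma$. So $Q\cap\{\lambda=0\}$ embeds in $\prod_{p\in P}Q_{e'}(x_p)$, where $e'=\lfloor e/\gamma\rfloor$ and $\tau=1/t$.

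At a point $(u_p)_p$, the image of $I$ contains the ideal of $\C[t]^\gamma$ generated by the coordinates of the $t^{e''}u_p$, for some $e''=e'+O(1)$. The fibre of $\mathcal{N}$ thus has dimension at most $O(1)$ plus the total number of base points of the $u_p$. This applies at the vertex, so $\mathcal{N}$ is a finite $\cO(A)$-module by the graded Nakayama lemma.

The locus in $Q$ where the fibre of $\mathcal{N}$ has dimension $>k'$ is a closed cone. Intersecting with $\lambda=0$ and using (\ref{based}), we see that its dimension is at most $re-2k'+O(1)$.

Take a point of $A$ where the fibre has dimension at most $k'$. Near it, $\mathcal{N}$ has $k'$ homogeneous generators. Applying the Cayley--Hamilton theorem to $t$ and clearing denominators, we get a homogeneous element of $I\cap\cO(A)[t]$, of degree $k'$ in $t$, whose leading coefficient is non-zero at the point. Choose finitely many such elements $q_i$, with leading coefficients $h_i$, which account for all these points. Put
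\[
A^k:=\bigcup_i\{h_i\neq0\},\qquad\hat A:=\Big\{(y,\eta):y\in A,\ \sum_i\eta_ih_i(y)=1\Big\},\qquad q_0:=\sum_i\eta_iq_i .
\]
Then $q_0$ is monic and belongs to $I\cdot\cO(\hat A)$.

By (\ref{null}) and Serre vanishing, there is a constant $k_1\geq\deg\Delta$ with the following property. If $\chi\in H^0(\cO(k_1P-\Delta))$, $x^\mu$ is a monomial of degree $N-1$, and $\mathbf{e}_j$ is a basis vector of $\C^c$, then
\begin{equation}\label{glob}
\chi\,x^\mu\,\mathbf{e}_j=df\cdot v+\sum_if_iv_i ,
\end{equation}
where $v$ and the $v_i$ are vectors of forms with coefficients in $\Gamma(M^{-1})$. Since $P$ avoids $\Delta$, we can choose $\chi\in\C[t,\lambda]$ monic in $t$. Take $k'=k-k_1$ and $q:=\chi q_0$. (If $k<k_1$, take $A^k$ empty.)

Now $q_0^{N-1}$ is a combination of the $u^\mu$ with coefficients in $\Gamma(L^{1-N})$, after extending scalars to $\cO(\hat A)$. Substitute $u$ in (\ref{glob}), and multiply by these coefficients and by the $j$-th component of an element of $\Gamma(E(P))$. The first term lies in $df(u)\,\Gamma(L(-S_0))^{n+1}$, which is the image of $d\Phi$. The other terms lie in
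\[
(F_1,\dots,F_\rho)\,\Gamma\Big(\bigoplus_jL^{d_j}\otimes M(-2S_0)\Big)\subset(F_1,\dots,F_\rho)\,\Gamma(E(P)).
\]
This proves (\ref{ideal}).
\end{proof}

\subsubsection{Solutions with few base points}

Let $\hat Q\subset\hat A$ be the inverse image of $Q$. The second step of the next proof is in the spirit of Teissier's idealistic Bertini theorem \cite{Tei77}.

\begin{lemma}\label{lem_few}
If $j+k\leq3R$, the pull-back to $\hat Q$ of the morphism $\cK(\fn_{j+k})\to\cK(\fn_j)$ factors equivariantly through a zero complex.
\end{lemma}

\begin{proof}
\emph{Step 1: an intermediate complex.} Put $B':=\bigoplus_i\C[t]_{<b_i-Nk}$. Define $\fn'_j\subset B'^\vee$ in the same way as $\fn_j$: it consists of the linear forms which factor through no divisor $NZ$ with $Z\in\PP^j$. Multiplication by $q^N$ embeds $B'$ in $B$. The stable open set
\[
T:=\{(y,\alpha)\in\hat A\times B^\vee:\alpha\circ q(y)^N\in\fn'_j\}
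\]
contains $\hat A\times\fn_{j+k}$ and is contained in $\hat A\times\fn_j$. Define $\cW(T)$ on $\hat A$ as before. By smooth base change, it suffices to show that its $!$-restriction to $\hat Q$ is zero.

Put $G(y,z):=F(y)-q(y)^Nz$ on $\hat A\times B'$, and $Y:=G^{-1}(0)$. The projection embeds $Y$ in $\hat A$ as a closed subset, and $\hat Q=Y\cap\{z=0\}$. Apply orthogonality on the fibres of $\alpha\mapsto\alpha\circ q^N$. Up to a shift, we get
\[
\cW(T)=\Q_{Y\cap\{\lambda\neq0\}}\otimes\mathrm{pr}_2^*\cF ,
\]
where $\cF$ is the compactly supported direct image on $B'$ of the constant sheaf on $\{(z,\alpha')\in B'\times\fn'_j:\re\alpha'(z)\geq0\}$. By contraction, the costalk of $\cF$ at $0$ is $R\Gamma_c(B',\cF)$. This vanishes, because $0\notin\fn_j'$.

It remains to check the hypothesis of lemma \ref{lem_SS} for $H=\hat A$ and for $H=\hat A\cap\{\lambda=0\}$. We treat both at once, by using only tangent vectors with $d\lambda=0$.

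\emph{Step 2: arcs.} Let $y$, $z$, $\alpha$ be as in that lemma. From now on, $\lambda$, $X$, $q$, $F$ and $G$ denote their values at $(y,z)$. Let $\mathfrak{g}\subset\mathfrak{o}$ be the ideal generated by the coefficients of $G$. Let $K\subset B(\mathfrak{o})$ be generated by $\mathfrak{g}B(\mathfrak{o})$ and the images under $d_yG$ of the $\mathfrak{o}$-valued tangent vectors with $d\lambda=0$. By assumption $\alpha(K)\subset s\mathfrak{o}$, so it is enough to prove that $q^NB'(\mathfrak{o})\subset K$.

Choose a set $\mathcal{I}$ of $\rho$ indices such that $\C^\nu=\ker d\Phi(1,0,x)\oplus\C^{\mathcal{I}}$. Comparing leading coefficients shows that $B(\mathfrak{o})$ maps isomorphically onto the $\mathfrak{o}[t]$-module
\[
\Pi:=\mathfrak{o}[t]^\rho\Big/d\Phi\Big(\bigoplus_{i\in\mathcal{I}}t^{a_i}\mathfrak{o}[t]\Big).
\]
Put $\Pi':=q^{N-1}\Pi$. We have $d_yG=dF-Nq^{N-1}z\,dq$ and $z\equiv0$. Since $\hat A\to A$ is smooth, it follows that
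\[
K':=K+s\Pi'=d\Phi\Big(\bigoplus_i\mathfrak{o}[t]_{<a_i}\Big)+\mathfrak{g}\Pi+s\Pi' .
\]

We claim that $K'$ is stable under multiplication by $t$. For this it suffices to find, for each $v\in\ker d\Phi(1,0,x)$, polynomials $X_i'=v_it^{a_i}+(\text{lower terms})$ in $\mathfrak{o}[t]$ with $d\Phi(X')\in K'$.

Since $x$ is generic, there is a derivation $\partial$ of $\C$ over $k_0$ with $\partial x=v$. Let it act coefficientwise on $\mathfrak{o}[t]$. It preserves every ideal of $\mathfrak{o}$, so $\partial\lambda=\theta\lambda$ for some $\theta\in\mathfrak{o}$. Put
\[
D:=\partial+\theta\,t\frac{d}{dt},\qquad X_i':=(D-\theta a_i)X_i .
\]
Then $X'$ has the required shape. The derivation $D$ kills the coefficients of $\Phi$, and $Dt=\theta t$, $D\lambda=\theta\lambda$. The chain rule and Euler's identity give
\[
d\Phi(X')_i=(D-\theta b_i)F_i=(D-\theta b_i)(G_i+q^Nz_i)\ \in\ \mathfrak{g}\,\mathfrak{o}[t]+sq^{N-1}\mathfrak{o}[t].
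\]
This proves the claim.

Hence $K'$ contains $d\Phi(\mathfrak{o}[t]^\nu)$. It also contains $F_i\Pi$, because $F_i=G_i+q^Nz_i$. By (\ref{ideal}), $\Pi'\subset K+s\Pi'$. Nakayama's lemma gives $\Pi'\subset K$, and so $q^NB'(\mathfrak{o})\subset K$.
\end{proof}

\subsubsection{Solutions with many base points}

\begin{lemma}\label{lem_many}
Let $j\leq3R$ and let $\Sigma\subset Q$ be closed. Then $H^i_c(\Sigma,\cK(\fn_j))=0$ for
\[
i>\max\big(2b+2\dim\Sigma,\ \dim A+b+j+\dim\Sigma+1\big).
\]
\end{lemma}

\begin{proof}
The complex $\cK(B^\vee)$ is a sheaf placed in degree $2b$. By excision, it suffices to show, for each $j\leq3R$, that
\begin{equation}\label{graded}
H_c^i(\Sigma,\cK(\fN_j\sm\fN_{j-1}))=0\quad\text{for }i>\dim A+b+j+\dim\Sigma ,
\end{equation}
where $\fN_{-1}=\varnothing$.

Let $\Lambda_j\to\PP^j$ be the vector bundle with fibres $\Lambda_{Nt^*Z}$. It has rank $\rho Nj$. Let $\Lambda_j^*$ be the open set of pairs $(Z,\alpha)$ such that $Z$ is minimal for $\alpha$. It maps homeomorphically onto $\fN_j\sm\fN_{j-1}$.

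Given a sheaf $\cF$ on $\Lambda_j$, pull it back to the subset $\{\lambda\neq0,\ \re\alpha(F)\geq0\}$ of $A\times\Lambda_j$, and take the compactly supported direct image on $A\times\PP^j$. Call the result $\tilde\cW(\cF)$, and let $\tilde\cK(\cF)$ be its $!$-restriction to $Q\times\PP^j$. Since $\PP^j$ is proper, the group in (\ref{graded}) is $H^i_c(\Sigma\times\PP^j,\tilde\cK(\Q_{\Lambda_j^*}))$.

\emph{Step 1: the support.} View $X-(x_it^{a_i})_i$ as a section of $\bigoplus_i\cO(a_i-1)$. Then $F$ is induced by a fibrewise polynomial map from this bundle to $\bigoplus_i\cO(b_i-1)$, depending on $\lambda$. Call a point of $\PP^1$ \emph{singular} for $y\in A$ if the fibrewise differential along $y$ is not surjective there. The point $\infty$ is never singular. Hence the closed set
\[
\mathcal{Z}:=\{(y,Z)\in Q\times\PP^j:\text{all points of $Z$ are singular for }y\}
\]
is finite over $Q$. We claim that $\tilde\cK(\Q_{\Lambda_j^*})$ is supported on $\mathcal{Z}$.

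Near a pair outside $\mathcal{Z}$, write $Z=Z'+Z''$, where $Z''\neq0$ is the part of $Z$ close to a non-singular point. Let $F''$ be the restriction of $F$ to $NZ''$. The jets of $X$ along $NZ'$ and $NZ''$ vary independently, so the map
\[
(y,Z)\longmapsto\big((\lambda,\ Z,\ \text{jet of $X$ along }NZ'),\ F''\big)
\]
is a submersion near our pair. Its target is a vector bundle with fibre coordinate $F''$.

The complex $\tilde\cW(\Q_{\Lambda_j^*})$ is pulled back from a complex on this bundle. Write $\alpha=\alpha'+\alpha''$ according to the decomposition of $Z$. Rescaling $\alpha''$ shows that this complex is equivariant under scaling of $F''$. Its compactly supported cohomology along the fibres is zero, because $\alpha''\neq0$. By contraction and smooth base change, the $!$-restriction of $\tilde\cW(\Q_{\Lambda_j^*})$ to $\{F''=0\}$ vanishes. That set contains $Q\times\PP^j$ locally, which proves the claim.

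\emph{Step 2: complete sums.} By orthogonality, $\tilde\cW(\Q_{\Lambda_j})=\Q_{Y_j\cap\{\lambda\neq0\}}[-2\rho Nj]$, where $Y_j\subset A\times\PP^j$ is defined by $F|_{NZ}=0$. By lemma \ref{lem_local}(1) and (\ref{atS}), the set $Y_j\cap\{\lambda\neq0\}$ has dimension at most $\dim A+j-\rho Nj$. Inside $Y_j$, the subset $Q\times\PP^j$ is locally defined by $b-\rho Nj$ equations. Hence
\begin{equation}\label{perv}
\tilde\cK(\Q_{\Lambda_j})\in{}^pD^{\leq\dim A+b+j}.
\end{equation}

\emph{Step 3: inclusion-exclusion.} For $0\leq k\leq j$, addition of divisors gives finite maps $\phi_k:\Lambda_{j-k}\times(\PP^1)^k\to\Lambda_j$. As in \cite{GM93}, the alternating parts for the symmetric groups form a resolution
\[
0\to\Q_{\Lambda_j^*}\to\Q_{\Lambda_j}\to\phi_{1*}\Q\to(\phi_{2*}\Q)^{\mathrm{alt}}\to\cdots\to(\phi_{j*}\Q)^{\mathrm{alt}}\to0 .
\]
Indeed, let $Z_0$ be the minimal divisor of $\alpha$. If $Z\neq Z_0$, the stalk at $(Z,\alpha)$ is the augmented cochain complex of the simplex with vertex set $|Z-Z_0|$, which is exact.

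Let $\mathcal{Z}_\Sigma$ be the part of $\mathcal{Z}$ over $\Sigma$, and let $\mathcal{Z}_k$ be its inverse image in $\Sigma\times\PP^{j-k}\times(\PP^1)^k$. By base change,
\[
H^i_c\big(\mathcal{Z}_\Sigma,\tilde\cK(\phi_{k*}\Q)\big)=H^i_c\big(\mathcal{Z}_k,\mathrm{pr}^*\tilde\cK(\Q_{\Lambda_{j-k}})\big).
\]
The set $\mathcal{Z}_k$ is finite over $\Sigma$, so $\mathrm{pr}:\mathcal{Z}_k\to Q\times\PP^{j-k}$ is quasi-finite. By (\ref{perv}), these groups vanish for $i>\dim A+b+j-k+\dim\Sigma$. The $k$-th term of the resolution is placed in degree $k$. Together with step 1, this gives (\ref{graded}).
\end{proof}

\subsubsection{Putting the two estimates together}

\begin{proof}[Proof of proposition \ref{prop_min}]
Take $k=2R$ and $\Sigma=Q\sm A^k$. By lemma \ref{lem_q}, $\dim\Sigma\leq a-b-4R+O(l)$. By lemma \ref{lem_many}, the map
\[
H^i_c(Q\cap A^k,\cK(\fn_{3R}))\longrightarrow H^i_c(Q,\cK(\fn_{3R}))
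\]
is surjective for $i>2a-R+O(l)$. Its source maps to zero in $H^i_c(Q\cap A^k,\cK(\fn_R))$ by lemma \ref{lem_few}, since pulling back to a bundle of affine spaces only shifts degrees.

By (\ref{cone}), the map $H^i_+(A_1\times\fn_{3R})\to H^i_+(A_1\times\fn_R)$ is therefore zero for $i>2a-R+O(l)$. Since $\fm_{3N\gamma R}\subset\fn_{3R}\subset\fn_R\subset\fm_R$, the same holds for
\[
H^i_+(A_1\times\fm_{3N\gamma R})\longrightarrow H^i_+(A_1\times\fm_R).
\]
By proposition \ref{prop_maj}(1), this last map is surjective for $i>2a-R/d$. So its target vanishes in the stated range.
\end{proof}

\subsection{Curves in proper subvarieties}\label{ss_sub}

To treat data which are not generic, we need a bound on the dimension of $\cM(L,w)_U$. For a closed set $Y\subset\tilde V$, not necessarily a cone, let $Q_e(x,Y)$ be the set of $u\in Q_e(x)$ with $u(\C)\subset Y$.

\begin{lemma}\label{lem_key}
Let $V$ be a smooth complex complete intersection of index $r\geq3$. There is an integer $e_0$ such that, for generic $x\in\tilde V^*$ and every closed $Y\subsetneq\tilde V$,
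\begin{equation}\label{key}
\dim Q_{e_0}(x,Y)\leq re_0-m-1 .
\end{equation}
\end{lemma}

\begin{proof}
We work in the based case, with $Q=Q_e(x)$ and $e$ large. Cohomology in this proof is $\Gm$-equivariant \cite{BL94}, and $h$ is the generator of the cohomology of a point. Let $\Xi\subset Q$ be an irreducible closed cone of dimension $re-\kappa$, with $\kappa\leq m$. We claim that $h^j$ vanishes on $Q\sm\Xi$ for some $j$ independent of $e$ and $\Xi$.

Let $\cG(T)$ be the Verdier dual of $\cK(T)$, shifted by $[-2a]$. Then $\cG(\{0\})=\Q_Q$ and $\cG(B^\vee)=\omega_Q[-2re]$, where $\omega_Q$ is the dualising complex. We have triangles
\[
\cG(\fN_k)\to\omega_Q[-2re]\to\cG(\fn_k),\qquad\Q_Q\to\cG(\fN_k)\to\cG(\fN_k\sm\{0\}).
\]
Consider the fundamental class $[\Xi]\in H^{2\kappa}_\Xi(Q,\omega_Q[-2re])$. By lemma \ref{lem_few} with $j=0$, its image in $H_\Xi^{2\kappa}(Q,\cG(\fn_k))$ vanishes on $Q\cap A^k$.

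By duality and lemmas \ref{lem_q} and \ref{lem_many}, the ordinary cohomology of $\cG(\fn_k)$ with supports in $\Xi\sm A^k$ vanishes in degrees $<k-O(1)$. The same then holds equivariantly. Take $k$ to be a sufficiently large constant. The image of $[\Xi]$ is then zero, so $[\Xi]$ lifts to a class $\eta\in H_\Xi^{2\kappa}(Q,\cG(\fN_k))$.

All weights on $B^\vee$ are negative, and $\dim\fN_k\leq j_0:=(cN+1)k$. So $h^{j_0}$ vanishes on $\fN_k\sm\{0\}$, and acts as zero on $\cG(\fN_k\sm\{0\})$. Thus $h^{j_0}\eta$ lifts to a class $\eta'\in H_\Xi^{2\kappa+2j_0}(Q,\Q)$.

The weights on $A$ are positive, so the class of $\Xi$ in $A$ is a non-zero multiple of a power of $h$. Hence $h^{j_0}[\Xi]\neq0$ in $H^*(Q,\omega_Q)$. It follows that $\eta'$ has non-zero image in $H^*(Q,\Q)=\Q[h]$. Since $\eta'$ is supported on $\Xi$, the class $h^{\kappa+j_0}$ vanishes on $Q\sm\Xi$. This proves the claim, with $j=m+j_0$.

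As $V$ is rationally connected, there is an integer $e_1$ such that the curves in $Q_{e_1}(x)$ sweep out a dense subset of $\tilde V$. (The direction of the rulings is obtained by multiplying by linear polynomials.) Choose $v\in Q_{e_1}(x)\sm Q_{e_1}(x,Y)$, and let $e=e_1e_2$. The map $\psi\mapsto v\circ\psi$ is an equivariant map
\[
\tau\C[\tau]_{<e_2}\sm\{0\}\longrightarrow Q_e(x)\sm Q_e(x,Y).
\]
Its source has cohomology $\Q[h]/(h^{e_2})$. For large $e_2$, the claim therefore shows that $Q_e(x,Y)$ has no component of dimension at least $re-m$.
\end{proof}

The next lemma passes from one degree to all degrees and all genera. A different method of breaking curves into rational ones, with control of dimensions, is given in \cite{JLR26}.

\begin{lemma}\label{lem_break}
Let $L$ have degree $e\geq0$, and let $\mathcal{Y}$ be a closed subset of $\{f=0\}$ in the total space of $L^{\oplus(n+1)}$. Let $\mathcal{X}\subset H^0(L)^{n+1}$ be an irreducible locally closed set of sections of $\mathcal{Y}$. Suppose that, for some $u\in\mathcal{X}$ and infinitely many $p$, we have $u(p)\neq0$ and (\ref{key}) holds for $(x,Y)=(u(p),\mathcal{Y}_p)$. Then
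\[
\dim\mathcal{X}\leq\Big(r-\frac{r}{e_0+1}\Big)e+re_0 .
\]
\end{lemma}

\begin{proof}
Choose $k:=\lfloor e/(e_0+1)\rfloor+1$ such points $p_i$ outside $\Delta$, with sum $D$. Let $\mathcal{X}'\subset\mathcal{X}$ consist of the sections which agree with $u$ on $D$. Then $\dim\mathcal{X}\leq\dim\mathcal{X}'+k(m+1)$.

Choose a uniformiser $\tau$ and a trivialisation of $L$ at each $p_i$, and identify sections with $k$-tuples of power series. Choose a basis $(\epsilon_\beta)$ of $H^0(L(-D))^{n+1}$ adapted to the filtration by the spaces $H^0(L(-jD))^{n+1}$. Let $j_\beta$ be the level of $\epsilon_\beta$. Since $k(e_0+1)>e$, we have $1\leq j_\beta\leq e_0$. Put
\[
u_{\lambda,y}(\tau):=u(\lambda\tau)+\sum_\beta y_\beta\,\lambda^{-j_\beta}\epsilon_\beta(\lambda\tau).
\]
Its coefficients are polynomials in $(\lambda,y)$.

Impose $\psi(\lambda\tau,u_{\lambda,y}(\tau))=0$ for all local equations $\psi$ of $\mathcal{Y}$ at the points $p_i$. This defines a closed cone for the weights $1$ and $j_\beta$. Its slice $\lambda=1$ contains $\mathcal{X}'$. Because the basis is adapted, its slice $\lambda=0$ embeds in $\prod_iQ_{e_0}(u(p_i),\mathcal{Y}_{p_i})$. Hence $\dim\mathcal{X}'\leq k(re_0-m-1)$, and $\dim\mathcal{X}\leq kre_0$.
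\end{proof}

Call an irreducible family $\mathcal{X}\subset H^0(L)^{n+1}$ of solutions \emph{dominant} if its values at a general $p$ are dense in $\tilde V_p$. For a solution $u$ without base points, put
\[
\cT_u:=\ker\Big(df(u):L^{n+1}\to\bigoplus_jL^{d_j}\otimes M\Big).
\]
This is a vector bundle of rank $m+1$.

\begin{proposition}\label{prop_dim}
There are an open set $U$ as in theorem \ref{th_naive} and a constant $0<\varepsilon\leq1$ with the following properties.
\begin{enumerate}
\item A non-dominant irreducible family of solutions in $H^0(L)^{n+1}$ which meets $U$ has dimension at most $(r-\varepsilon)e+O(1)$.
\item For every datum, $\dim\cM(L,w)_U\leq\max(\xi,(r-\varepsilon)e)+O(1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
(1) First fix a smooth fibre $V$. Call $v\in Q_j(x)$ \emph{special} if it has no base point and $H^1(\cT_v(-m-2))\neq0$. Let $x$ be generic, and consider an irreducible family of special curves with fixed reduction modulo $\tau^{m+1}$. This family is not dominant. Otherwise $\cT_v(-m-1)$ would be generically generated by global sections for its general member $v$, and $v$ would not be special.

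All but countably many values of a curve in $Q_j(x)$ are generic. Lemmas \ref{lem_key} and \ref{lem_break} therefore give constants $0<\varepsilon_1\leq1$ and $C_1$ with
\begin{equation}\label{special}
\dim\{v\in Q_j(x)\text{ special}\}\leq(r-\varepsilon_1)j+C_1
\end{equation}
for all $j$.

Take these constants for a very general fibre, and choose a new integer $e_0\geq(C_1+m+1)/\varepsilon_1$. The condition that (\ref{special}) holds for all $j\leq e_0$ is constructible in $(p,x)$ and invariant under scaling of $x$. It holds at very general points, hence on a dense open set $U$. In the constant case it does not involve $p$.

We check (\ref{key}) for $x$ above $U$ and any closed $Y\subsetneq\tilde V_p$. Write an element of $Q_{e_0}(x,Y)$ as $\psi v$, where $\psi\in\C[\tau]_{\leq k}$, $\psi(0)=1$, and $v\in Q_{e_0-k}(x)$ has no base point. Special $v$ contribute dimension at most $(r-\varepsilon_1)e_0+C_1$.

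If $v$ is not special, then $Q_{e_0-k}(x)$ is smooth of dimension $r(e_0-k)$ at $v$, and evaluation at any $m+1$ distinct non-zero points is smooth there. For fixed $\psi$, the condition $(\psi v)(\C)\subset Y$ thus has codimension at least $m+1$. These $v$ contribute at most $k+r(e_0-k)-m-1$. This proves (\ref{key}), and lemma \ref{lem_break} gives (1).

(2) Consider a component of the locus without base points. If it is not dominant, apply (1). If it is dominant, let $u$ be a general member. By generic smoothness, the tangent space $H^0(\cT_u(-S))$ generates $\cT_u(-S)$ generically. This bundle then contains $\cO^{m+1}$ with torsion quotient, so $h^1\leq g(m+1)$. Its Euler characteristic is $\xi$, so the component has dimension at most $\xi+O(1)$.

Finally, a base divisor of degree $k$ depends on $k$ parameters. Removing it lowers $e$ by $k$ and $\xi$ by $rk$. The bound therefore holds on all of $\cM(L,w)_U$.
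\end{proof}

\subsection{Conclusion for the naive spaces}

\begin{proof}[Proof of theorem \ref{th_naive}]
For a family of data $\cE$, put
\[
\Err(\cE):=\LL^{-\xi}[\cM(\cE)_U]-[\cE]\fS_S .
\]
Let $\beta(e,l)$ be the supremum of $\wt\Err(\cE)-2\dim\cE$ over all non-empty families of degree $e\in\mathbb{Z}$ on divisors of degree $l$. By proposition \ref{prop_dim}, there are $0<\varepsilon\leq1$ and $C$ such that
\begin{equation}\label{trivial}
\beta(e,l)\leq\max\big(C,\ -\varepsilon e+C(l+1)\big).
\end{equation}

Choose a reduced fibre $P$ of $t$ disjoint from $S$, and move it to $\infty$. Sort the elements of $\cM(\cE)_U$ by the part $D$ of their base divisor supported on $P$. Let $\cE_D$ be the family of data $(L(-D),(w,x))$ on $S+P$, where $(L,w)\in\cE$ and $x\in\prod_{p\in P}\tilde V_p^*$ is arbitrary. Then
\[
\cM(\cE)_U=\bigsqcup_D\cM(\cE_D)_U,\qquad[\cE_D]=[\cE]\prod_{p\in P}[\tilde V_p^*].
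\]
Separating the factors of $\fS_S$ at $P$ gives
\begin{equation}\label{rec}
\Err(\cE)=\sum_D\LL^{-r\deg D-\gamma(m+1)}\Err(\cE_D).
\end{equation}

Put $e':=e-\deg D$. Suppose first that $e'$ is large and $l+\gamma\leq e'/8$. Let $\cE_D'\subset\cE_D$ be the set where $x$ lies above $U$ and the conclusion of proposition \ref{prop_min} holds. (We choose $P$ so that $U$ meets the fibres over it.) This set is constructible by lemma \ref{lem_weight}. By that proposition, it is dense in each fibre of $\cE_D\to\cE$, so its complement has dimension at most $\dim\cE_D-1$.

Over $\cE_D'$, every solution meets $U$. Apply (\ref{init}), using proposition \ref{prop_maj}(2) on the major arcs and lemma \ref{lem_weight} on the minor arcs. After adjusting $\varepsilon$ and $C$ once and for all, we get
\[
\wt\Err(\cE'_D)\leq2\dim\cE_D-\varepsilon e'+C(l+\gamma+1).
\]
For the remaining values of $e'$, we have $e'=O(l+1)$. The same bound then holds with $\cE_D':=\cE_D$, by (\ref{trivial}), after enlarging $C$.

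Substituting in (\ref{rec}), we obtain
\[
\beta(e,l)\leq\sup_{j\geq0}\Big(-2rj+\max\big(-\varepsilon(e-j)+C(l+\gamma+1),\ \beta(e-j,l+\gamma)-2\big)\Big).
\]
Starting from (\ref{trivial}), induction on $k\geq0$ now gives
\[
\beta(e,l)\leq\max\big(C-2k,\ -\varepsilon e+C(l+k\gamma+1)\big).
\]
Taking $k=\max(0,\lfloor\varepsilon e/(2C\gamma)\rfloor)$ proves the theorem, with new constants.
\end{proof}

\section{The space of morphisms}\label{s_Hom}

\subsection{Removing base points}

\begin{proof}[Proof of theorem \ref{th_main}]
We may assume that $\delta$ is constant on $W$. Using a Poincar\'e bundle, form the family $\tilde W_e$ of all data $(L,w)$ with $L\in\Pic^e(\sC)$ and $w$ above an element of $W$. It is a torsor over $\Pic^e(\sC)\times W$ under the units of $\cO_S$. Its class is therefore independent of $e$, and equals
\[
[\tilde W]:=[J(\sC)]\,[W]\,\LL^l(1-\LL^{-1})^{\#|S|}.
\]
Up to a scalar, a point of $\cM(\tilde W_e)_U$ is given by its base divisor, which lies in $X:=\sC\sm|S|$, and a section of $\sV$. Hence
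\[
\sum_e[\cM(\tilde W_e)_U]T^e=(\LL-1)\,Z_X(T)\sum_e[\Hom^e(\sC,\sV|W)_U]T^e .
\]
Write $Z_X(T)^{-1}=\sum_k\mu_kT^k$, where $\wt\mu_k\leq2k$. Then
\[
(\LL-1)\LL^{-\xi}[\Hom^e(\sC,\sV|W)_U]=\sum_{k\geq0}\mu_k\LL^{-rk}\big([\tilde W]\fS_S+\Err(\tilde W_{e-k})\big).
\]
By theorem \ref{th_naive}, the error terms have total weight at most $-\varepsilon e+O(l+1)$. By multiplicativity of Euler products, the main term is
\[
[\tilde W]\,\fS_S\,Z_X(\LL^{-r})^{-1}=[\tilde W]\prod_{p\in X}\left((1-\LL^{-1})\frac{[V_p]}{\LL^m}\right).
\]
Multiplying by $(\LL-1)^{-1}\LL^{1-g-(m+1)l+\delta}$ gives the stated formula.
\end{proof}

\begin{proof}[Proof of corollary \ref{cor_irr}]
If $C'$ is large, the error in theorem \ref{th_main} has smaller weight than the main term. The space then has the stated dimension, and exactly one component of that dimension.

On the other hand, $\cM(\tilde W_e)$ is locally cut out by $b$ equations in a bundle of affine spaces of rank $a$ over $\tilde W_e$. So every component of the space of sections has dimension at least $\dim\tilde W_e+\xi-1$, which is the stated value.
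\end{proof}

\subsection{The open set for hypersurfaces}

\begin{proof}[Proof of theorem \ref{th_sharp}(2)]
The choice of $U$ entered only through proposition \ref{prop_dim}(1), so we prove that statement with $U=V$.

Suppose that $V$ is general. By theorem 1.9 of \cite{JLR26}, every subvariety $Y\subsetneq V$ has Fujita invariant $a(Y,-K_V|_Y)<1$. Thus, on a resolution $Y'$ of $Y$, the class $K_{Y'}+r_YH$ is pseudo-effective for some $r_Y$ with $1\leq r_Y<r$, where $H$ is the hyperplane class.

Choose $e_0\geq(m+1)/(r-r_Y)$. A rational curve in $Y$ of degree $j\leq e_0$ through a general point lifts to a free curve on $Y'$. The based maps of degree $j$ therefore have dimension at most $r_Yj$. So (\ref{key}) holds for the cone over $Y$, at all points above a dense open subset of $Y$. Lemma \ref{lem_break} bounds the families contained in $Y$ which meet this subset. Noetherian induction, starting from the components of $V\sm U$, finishes the proof.

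Suppose now that $n\geq2d(d-1)$. It suffices to prove (\ref{special}) for every $x$. We use a variant in characteristic zero of Hase-Liu's bound for singular loci \cite{HL26}. Write $P_k:=H^0(\PP^1,\cO(k))$ and $j':=j-m-2$, which we may assume positive. If $v$ is special, a non-zero linear form $\alpha$ on $P_{(d-1)j+j'}$ kills all the spaces $\partial_if(v)P_{j'}$. So each $\partial_if(v)$ lies in
\[
K_\alpha:=\{\psi\in P_{(d-1)j}:\alpha(\psi P_{j'})=0\}.
\]

No non-zero $\chi\in P_{j'}$ satisfies $\alpha(\chi P_{(d-1)j})=0$. Otherwise $\alpha$ would factor through the divisor of $\chi$. As $\nabla f(v)$ is nowhere zero, this would force $\alpha=0$. Hence $\dim K_\alpha=(d-2)j+O(1)$.

At a general point of $\PP^1$, no non-zero element of $K_\alpha$ vanishes to order $\dim K_\alpha$, since the Wronskian is non-zero. Consider the linear space of $u\in P_j^{n+1}$ vanishing at that point to order at least $\dim K_\alpha/(d-1)$. It meets the cone $\{u:\nabla f(u)\in K_\alpha^{n+1}\}$ only at $0$. This cone therefore has dimension at most $(n+1)\frac{d-2}{d-1}j+O(1)$.

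Letting $\alpha$ vary, we find that the special curves have dimension at most
\[
\Big(r+2d-\frac{n+1}{d-1}\Big)j+O(1).
\]
Since $n+1>2d(d-1)$, this is (\ref{special}).
\end{proof}

\subsection{Optimality}\label{ss_fail}

\begin{proof}[Proof of theorem \ref{th_sharp}(1) and (3)]
For $r\geq3$, the principle is theorem \ref{th_main}. For the negative statements, prescribe the values of the map at two distinct points of $\sC$. Since $m\geq3$, the variety $V$ has Picard rank one, and the predicted Euler product converges to $1$ plus a class of negative weight. Equidistribution would thus force the space of such maps meeting $U$ to have dimension
\[
re-m(g+1)
\]
for all large $e$.

If $r=2$, then $V$ is covered by lines; if $r=1$, it is covered by conics (\cite{Kol96}, section V.4). Given $U$, choose a smooth curve of this family which meets $U$, and prescribe two values in its intersection with $U$. For large $k$, the maps of degree $k$ from $\sC$ to this curve with the prescribed values form a family of dimension $2k-(g+1)=re-(g+1)$. This is too large, which proves (1).

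The Fermat hypersurface contains a linear space of dimension $k=\lfloor(n-1)/2\rfloor<m$. If $n\leq2d-1$, then $k+1\geq r$. The maps to this linear space with two prescribed values have dimension $(k+1)e-k(g+1)$ for large $e$. This is again too large, which proves (3).
\end{proof}

\end{document}
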